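\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\Sup}{\overline{\mathcal S}}
\newcommand{\Sub}{\underline{\mathcal S}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Fully nonlinear Stefan problems]{Fully nonlinear two-phase Stefan problems: continuity of the temperature and Perron solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-phase Stefan problem with a different fully nonlinear parabolic equation in each phase and a general nonlinear law for the velocity of the interface. We prove that the temperature has a universal logarithmic modulus of continuity, which is a non-divergence counterpart of the theorem of Caffarelli and Evans. We also show that the Cauchy-Dirichlet problem has a continuous viscosity solution for all continuous data. The modulus becomes H\"older when the velocity law is superlinear, while for sublinear laws there is no modulus at all in dimension $n\ge3$.
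\end{abstract}

\maketitle

\section{Introduction}

We consider the temperature $u$ of a medium with a liquid phase $\{u>0\}$ and a solid phase, when heat diffuses according to equations that are not in divergence form. Writing $z=(x,t)\in\R^n\times\R$, the problem is
\begin{equation}\label{P}
\left\{
\begin{array}{ll}
u_t=\F^+(D^2u,z), & \hbox{in}\quad \{u>0\},\\[4pt]
u_t=\F^-(D^2u,z), & \hbox{in}\quad \{u\le0\}^\circ,\\[4pt]
V=G(z,\nu,|\nabla u^+|,|\nabla u^-|), & \hbox{on}\quad F(u):=\p\{u>0\}.
\end{array}
\right.
\end{equation}
Here $\nu$ is the spatial unit normal pointing into the liquid, $V$ is the normal speed at which the liquid advances, and solutions are understood in the viscosity sense (see Section 2). The operators $\F^\pm$ are continuous and uniformly elliptic with constants $\lambda,\Lambda$, and $\F^\pm(0,z)=0$. They need not be convex, nor related to each other. The law $G(z,\nu,a,b)$ is continuous, nondecreasing in $a\ge0$ and nonincreasing in $b\ge0$. We assume that a much steeper phase invades the other one: for some $L\ge1$ and $q>0$,
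\begin{equation}\label{G}
G\ge \frac{a^q}{L}\quad\hbox{if}\quad a\ge L(1+b),\qquad\qquad
G\le-\frac{b^q}{L}\quad\hbox{if}\quad b\ge L(1+a).
\end{equation}
The classical Stefan problem has $\F^\pm=\Delta$ and $G=a-b$, so $q=1$. More generally, \eqref{G} holds with $q=1$ if $G(z,\nu,0,0)$ is bounded and $G_a$, $-G_b$ lie between two positive constants.

Our purpose is to answer two basic questions about \eqref{P}: whether the temperature has an a priori modulus of continuity, and whether continuous solutions exist.

For the classical problem both answers are known. Continuity was proved by Caffarelli and Friedman \cite{CF} for one phase, and by Caffarelli and Evans \cite{CE}, DiBenedetto \cite{DiB}, Sacks \cite{Sa} and Ziemer \cite{Z} for two phases. Baroni, Kuusi and Urbano \cite{BKU} obtained a modulus $|\log r|^{-\sigma}$ in the two-phase case, with later improvements in low dimensions by Liao \cite{L} and by Gianazza, Liao and Urbano \cite{GLU}. These works depend on the weak formulation $\p_t\beta(u)=\operatorname{div}A$ and on its energy inequalities.

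There is no such formulation when $G$ is nonlinear or when the operators are not in divergence form. Viscosity solutions for general laws $G$ were introduced by Athanasopoulos, Caffarelli and Salsa \cite{ACS1,ACS2}. Their regularity theory was extended to fully nonlinear operators by Milakis \cite{M} and to variable coefficients by Ferrari and Salsa \cite{FS}; see \cite{DFS,YW,FGJ} for recent perturbative results. This theory starts from a given continuous solution whose free boundary is Lipschitz or flat. Kim \cite{K} and Kim and Po\v z\'ar \cite{KP} developed comparison and existence for viscosity solutions of the classical one-phase and two-phase problems. To our knowledge, neither a modulus of continuity nor a general existence theorem was available for the two-phase problem \eqref{P}, even for the heat equation with a nonlinear law $G$.

Our first theorem gives the modulus. We write $Q_r(z_0)=B_r(x_0)\times(t_0-r^2,t_0)$ and $Q_r=Q_r(0,0)$.

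\begin{thm}[Modulus of continuity]\label{T1}
Assume that \eqref{G} holds with $q\ge1$, and let $u$ be a bounded viscosity solution of \eqref{P} in $Q_1$. Then for all $z_0\in\overline{Q}_{1/2}$ and $0<r\le1/2$,
\begin{equation}\label{mod}
\osc_{Q_r(z_0)}u\le C\,(1+\|u\|_{L^\infty(Q_1)})\cdot
\begin{cases}|\log r|^{-\sigma}&\hbox{if } q=1,\\ r^\alpha&\hbox{if } q>1.\end{cases}
\end{equation}
Here $\sigma>0$ depends only on $n,\lambda,\Lambda$, while $C$ and $\alpha>0$ depend also on $L$ and $q$.
\end{thm}

No modulus of continuity of $\F^\pm$ or $G$ enters the estimate, and nothing is assumed about the free boundary. A more general statement is given in Theorem \ref{T4}.

Next, let $\Omega$ be a bounded domain with an exterior tangent ball at every boundary point. Set $\Omega_T=\Omega\times(0,T)$, and assume that $G$ is continuous for $z\in\overline{\Omega_T}$. Given a bounded continuous function $\varphi$ on the parabolic boundary $\p_p\Omega_T$, let
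$$\mathcal A:=\{v\in C(\overline\Omega\times[0,T))\ |\ v\hbox{ is a supersolution of \eqref{P} in }\Omega_T,\ \ v\ge\varphi\hbox{ on }\p_p\Omega_T\}.$$

\begin{thm}[Existence]\label{T2}
Assume that \eqref{G} holds with $q\ge1$. Then $u:=\inf_{v\in\mathcal A}v$ is continuous in $\overline\Omega\times[0,T)$, equals $\varphi$ on $\p_p\Omega_T$, and is a viscosity solution of \eqref{P} in $\Omega_T$.
\end{thm}

The linear growth of the classical law is exactly the threshold in Theorem \ref{T1}.

\begin{prop}\label{T3}
Let $n\ge3$ and $0<q\le1$. There is a bounded classical solution of \eqref{P} in $\R^n\times(-t_0,0)$, with $\F^\pm=\Delta$ and $G=g(t)(a^q-b^q)$, $C^{-1}\le g\le C$, such that for all small $r$
$$\osc_{Q_r}u\ge c\quad\hbox{if}\quad q<1,\qquad\qquad \osc_{Q_r}u\ge c\,|\log r|^{-2}\quad\hbox{if}\quad q=1.$$
\end{prop}

The case $q=1$ reproduces the behavior of the melting ice balls of Herrero and Vel\'azquez \cite{HV}, and is included for completeness. We do not determine the best value of $\sigma$, and we do not address uniqueness.

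The strategy comes from the work of Beck, De Silva and Savin \cite[Section 3]{BDS} on the elliptic two-phase problem, which builds on \cite{DS}. They use that $u^+$ and $u^-$ are subsolutions with disjoint supports. At each scale either $u^+$ decays, or the negative phase has small measure. In the second case $u^-$ is so small that a radial barrier is incompatible with the free boundary condition. This gives the continuity of the Perron solution with no monotonicity formula and no relation between the two operators.

In the Stefan problem a steep positive phase is not a contradiction. It only makes the interface move, and it does so slowly: for $q=1$ and a temperature of size $\omega$, crossing a ball of radius $\rho$ takes time $\rho^2/\omega$. The barrier has to be supplied with heat during all this time. Moreover, a solid phase of small measure may leave no ball of a definite size free of ice. We overcome both difficulties with a maximal function built on the long cylinders of radius $\rho$ and length $\rho^2/\omega$. Where it is small, the argument of \cite{BDS} can be run at every scale, and a whole paraboloid of liquid opens up. This replaces the De Giorgi iteration of the divergence theory. The final step, in which a measure threshold that is a power of $\omega$ produces a logarithmic modulus, is as in \cite{BKU}.

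Section 2 contains the definitions and the comparison with barriers. In Section 3 we show that a solid phase of small measure melts. Theorem \ref{T1} is proved in Section 4, Theorem \ref{T2} in Section 5, and Proposition \ref{T3} in Section 6.

\section{Preliminaries and definitions}

Constants that depend only on $n,\lambda,\Lambda,L,q$ are called universal. The symbols $\nabla$ and $D^2$ refer to the space variables.

\subsection{Preliminaries on fully nonlinear operators}
The Pucci operators are
$$\M^-(M)=\lambda\operatorname{tr}M^+-\Lambda\operatorname{tr}M^-,\qquad \M^+(M)=-\M^-(-M),$$
and uniform ellipticity means $\M^-(M-N)\le\F^\pm(M,z)-\F^\pm(N,z)\le\M^+(M-N)$. We fix $\gamma:=n\Lambda/\lambda$, so that
\begin{equation}\label{rad}
\M^-(D^2|x|^{-\gamma})=\gamma(\lambda+\Lambda)|x|^{-\gamma-2}.
\end{equation}
A \emph{Pucci subsolution} is a locally bounded upper semicontinuous function with $w_t\le\M^+(D^2w)$ in the viscosity sense. Its negative is a \emph{Pucci supersolution}. We use the estimates of Krylov and Safonov in the following form, see \cite{W,IS}.

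\begin{thm}\label{KS}
a) If $w\ge0$ is a bounded Pucci subsolution in $Q_r(z)$, then
$$\sup_{Q_{r/2}(z)}w\le \frac{C}{|Q_r|}\int_{Q_r(z)}w.$$

b) Let $\theta\in(0,1/4)$ and $Q^-:=Q_2(0,-2\theta^2)$. If $w\ge0$ is a Pucci supersolution in $Q_3$, then
$$\Big(\int_{Q^-}w^p\Big)^{1/p}\le C(\theta)\inf_{Q_\theta}w.$$
The constants depend on $n,\lambda,\Lambda$, and the exponent $p>0$ does not depend on $\theta$.
\end{thm}

The usual statements concern continuous functions and one fixed pair of cylinders. The version above follows by sup- and inf-convolution and by covering.

\subsection{Definition and properties of viscosity solutions}
For $a>0$, $b\ge0$ and a function $\psi(x,t)$ of class $C^2$ we write
$$[\psi]_{a,b}:=a\psi^+-b\psi^-,\qquad
H_{a,b}[\psi]:=|\nabla\psi|\,G\Big(z,\frac{\nabla\psi}{|\nabla\psi|},a|\nabla\psi|,b|\nabla\psi|\Big),$$
with $H_{a,b}[\psi]:=0$ where $\nabla\psi=0$. The free boundary condition for $[\psi]_{a,b}$ reads $\psi_t=H_{a,b}[\psi]$ on $\{\psi=0\}$. The next definition is the parabolic form of the one in \cite{BDS}. Touching always takes place in a full space-time neighborhood.

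\begin{defn}\label{def}
A continuous function $u$ is a supersolution (resp.\ subsolution) of \eqref{P} if

1) it is a viscosity supersolution (resp.\ subsolution) of the first two equations;

2) whenever $[\psi]_{a,b}$ touches $u$ from below (resp.\ above) at $z_0\in F(u)$, with $\psi(z_0)=0$ and $\nabla\psi(z_0)\ne0$, we have $\psi_t\ge H_{a,b}[\psi]$ (resp.\ $\le$) at $z_0$.

\noindent It is a solution if it is both.
\end{defn}

For a supersolution the second equation needs to be checked only where $u<0$, since a test function at any other point of $\{u\le0\}^\circ$ has a local maximum. Also, if $[\psi]_{a,b}$ touches $u$ from below at a point where $\psi=0$ and $\nabla\psi\ne0$, that point lies on $F(u)$. Hence the minimum of two supersolutions is a supersolution.

Suppose that 2) fails for some test function. Replace $\psi$ by $\psi+N\psi^2$ (resp.\ $\psi-N\psi^2$) with $N$ large, and change $a,b$ slightly. We obtain a test function for which 2) still fails and
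\begin{equation}\label{norm}
\psi_t<\M^-(D^2\psi),\quad b>0\qquad\big(\hbox{resp.}\quad\psi_t>\M^+(D^2\psi)\big)\qquad\hbox{at } z_0.
\end{equation}

\begin{lem}\label{class}
Let $a>0$ and $b\ge0$. If $\psi_t\ge\M^+(D^2\psi)$ in an open set, and $\psi_t\ge H_{a,b}[\psi]$ on $\{\psi=0\}$, then $[\psi]_{a,b}$ is a supersolution there.
\end{lem}

\begin{proof}
Part 1) is clear. Let $[\phi]_{a',b'}$ touch $[\psi]_{a,b}$ from below at a free boundary point, as in 2). Comparing the first order expansions, we find $(\nabla\psi,\psi_t)=s(\nabla\phi,\phi_t)$ with $s>0$, $a'\le sa$ and $b'\ge sb$. By the monotonicity of $G$,
$$\phi_t=s^{-1}\psi_t\ge s^{-1}H_{a,b}[\psi]=H_{sa,sb}[\phi]\ge H_{a',b'}[\phi].\qedhere$$
\end{proof}

\subsection{Barriers and the $\mathcal S$ classes}
The estimates use only the properties listed below. We state them for semicontinuous functions, because the Perron solution is not known in advance to be continuous.

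\begin{defn}\label{bar}
Let $D=\overline U\times[t_1,t_2]$, with $U$ open and bounded. A \emph{lower barrier} in $D$ is a function $[\psi]_{a,b}$, with $a,b>0$ and $\psi\in C^2$ near $D$, such that
$$\psi_t<\M^-(D^2\psi)\quad\hbox{in } D,\qquad\qquad \nabla\psi\ne0,\quad \psi_t<H_{a,b}[\psi]\quad\hbox{on } D\cap\{\psi=0\}.$$
An \emph{upper barrier} satisfies the opposite inequalities, with $\M^+$ in place of $\M^-$.
\end{defn}

\begin{defn}\label{S}
A locally bounded lower semicontinuous function $v$ in an open set belongs to $\Sup$ if

1) $v_t\ge\M^-(D^2v)$ holds in the viscosity sense at every point where $v\ne0$;

2) if $\Phi$ is a lower barrier in a set $D$ contained in the domain of $v$, and $\Phi<v$ on $\p_pD$, then $\Phi\le v$ in $D$.

\noindent The class $\Sub$ is defined in the same way, with upper semicontinuous functions, $\M^+$ and upper barriers.
\end{defn}

Thus $u\in\Sub$ if and only if $-u$ is in the class $\Sup$ of the law
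\begin{equation}\label{flip}
G'(z,\nu,a,b):=-G(z,-\nu,b,a),
\end{equation}
which satisfies the same hypotheses as $G$. Property 1) implies that
\begin{equation}\label{pm}
v^-\hbox{ is a Pucci subsolution if } v\in\Sup,\qquad u^+\hbox{ is a Pucci subsolution if } u\in\Sub.
\end{equation}
The rescaling $\omega^{-1}u(x_0+rx,t_0+r^2t)$ preserves both classes if $G$ is replaced by
\begin{equation}\label{scale}
\tilde G(a,b)=r\,G(\omega a/r,\,\omega b/r),
\end{equation}
where the variables $z,\nu$ are omitted.

\begin{lem}[Comparison]\label{comp}
Let $v\in C(D)$ be a supersolution of \eqref{P} in the interior of $D$, and let $\Phi$ be a lower barrier with $\Phi<v$ on $\p_pD$. Then $\Phi\le v$ in $D$. The symmetric statement holds for subsolutions. In particular, supersolutions belong to $\Sup$ and subsolutions belong to $\Sub$.
\end{lem}

\begin{proof}
Let $\Phi=[\psi]_{a,b}$ and $f:=v^+/a-v^-/b-\psi$, so that $f>0$ on $\p_pD$. By compactness, the conditions imposed on $\{\psi=0\}$ hold on $D\cap\{|\psi|\le\eps_0\}$ for some $\eps_0>0$.

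Assume that $f$ takes a negative value. By continuity there is $t_3\le t_2$ such that $f>-\eps_0$ for $t\le t_3$, and $f<0$ at some point with $t<t_3$. For small $s>0$, the function $f+s/(t_3-t)$ attains a negative minimum over $\{t<t_3\}$ at an interior point $z$. Then $[\tilde\psi]_{a,b}$ touches $v$ from below at $z$, where $\tilde\psi=\psi-s/(t_3-t)+const$, and $\tilde\psi_t<\psi_t$. If $v(z)\ne0$, this contradicts the equation in the phase of $z$. If $v(z)=0$, then $0<\psi(z)<\eps_0$ and we contradict the free boundary condition.

For a subsolution $u$ there is one more case, namely $u(z)=0$ with $z\in\{u\le0\}^\circ$. Then $b\tilde\psi$ touches $u$ from above at $z$, and we contradict the equation for $\F^-$.
\end{proof}

\section{The melting of a small solid phase}

In this section we assume, in place of \eqref{G}, that for some $\kappa\in(0,1]$
\begin{equation}\label{Gk}
G\ge\kappa a\quad\hbox{if}\quad a\ge L(1+b),\qquad\qquad G\le-\kappa b\quad\hbox{if}\quad b\ge L(1+a).
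\end{equation}
Universal constants do not depend on $\kappa$. By \eqref{scale}, condition \eqref{Gk} is preserved by the dilations $v(rx,r^2t)$ with $r\le1$. To verify the conditions on $\{\psi=0\}$ in Definition \ref{bar}, it is enough to check that
\begin{equation}\label{chk}
a|\nabla\psi|\ge L(1+b|\nabla\psi|),\qquad \psi_t<\kappa a|\nabla\psi|^2.
\end{equation}

We begin by showing that a hot ball does not freeze immediately.

\begin{lem}\label{pers}
There is a universal $\theta\in(0,1/4)$ with the following property. Let $0<\tau\le3\theta^2$, and let $v\in\Sup$ in a neighborhood of $D=\overline B_{1/4}\times[0,\tau]$. If $v\ge-1$ in $D$ and $v(\cdot,0)\ge1/4$ in $\overline B_{1/4}$, then $v\ge1/10$ in $B_\theta\times[0,\tau]$.
\end{lem}

\begin{proof}
Let $N=2n\Lambda+1$, and for small $\eps>0$ set
$$\psi=\eps^2-|x|^2-Nt,\qquad a=\frac1{5\eps^2},\qquad b=33,\qquad 3\theta^2=\frac{\eps^2}{4N}.$$
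Then $\psi_t<\M^-(D^2\psi)$. On $D\cap\{\psi=0\}$ we have $\eps\le|\nabla\psi|\le2\eps$ and $\psi_t<0$, so \eqref{chk} holds if $\eps$ is small universal. Thus $[\psi]_{a,b}$ is a lower barrier. It is at most $1/5$ at $t=0$, and less than $-1$ on $|x|=1/4$, where $\psi\le-1/32$. Hence it lies below $v$ in $D$. Since $\psi\ge\eps^2/2$ for $|x|\le\eps/2$, the conclusion follows. We take $\eps$ small enough that $\theta\le\eps/2$ also holds, by increasing $N$ if necessary.
\end{proof}

From now on $\theta$ denotes this constant. The next lemma is where we use the idea of \cite{BDS}. Smallness in measure makes the negative part negligible, and then a radial barrier pushes the free boundary outward.

\begin{lem}\label{step}
There are universal $\rho_0,\eta\in(0,1)$ and $A>1$ with the following property. Let $\rho\le\rho_0$, $S\ge A/\kappa$, and let $v\in\Sup$ in $\mathcal C=B_{4\rho}\times(-S\rho^2,0)$. Assume that
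$$v\ge-1\ \hbox{ in }\mathcal C,\qquad v>0\ \hbox{ in } B_{\rho/2}\times(-S\rho^2,0),\qquad |\{v<1/2\}\cap\mathcal C|\le\eta\rho^{n+2}.$$
Then $v\ge1/4$ in $B_{3\rho/2}\times(-\rho^2,0)$.
\end{lem}

\begin{proof}
We replace $v$ by $v(\rho x,\rho^2t)$. By \eqref{scale}, the first condition in \eqref{chk} can now be relaxed to
\begin{equation}\label{chk2}
a|\nabla\psi|\ge L(\rho+b|\nabla\psi|).
\end{equation}

The function $v^-$ is a Pucci subsolution in $B_4\times(-S,0)$, and $(1/2-v)^+$ is a Pucci subsolution in every open set where $v>0$. In these sets both are bounded by $1$, and they vanish outside a set of measure $\eta$. Theorem \ref{KS} a), applied in cylinders of radius $1/8$, gives for small $\eta$
\begin{equation}\label{supply}
v\ge-C\eta\quad\hbox{in }\overline B_3\times(1-S,0),\qquad\qquad v\ge1/4\quad\hbox{in }\overline B_{1/4}\times(1-S,0).
\end{equation}

In the annulus $1/4\le|x|\le3$ we consider
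$$\psi=|x|^{-\gamma}-(5/2)^{-\gamma}+\beta t,\qquad a=\tfrac15\,4^{-\gamma},\qquad b=\frac a{2L},\qquad\beta=c\kappa.$$
Here $|\nabla\psi|\ge c_1:=\gamma3^{-\gamma-1}$, so \eqref{chk2} holds for $\rho\le\rho_0:=ac_1/(2L)$. Using \eqref{rad}, we choose $c$ small universal so that
$$\beta<\M^-(D^2\psi),\qquad\beta<\kappa ac_1^2,\qquad 2\beta<2^{-\gamma}-(5/2)^{-\gamma}.$$
Then $\Phi=[\psi]_{a,b}$ is a lower barrier. We use it on the time interval $[t_1,t_2]$, where $t_1=-(4^\gamma+1)/\beta$ and $t_2<0$ is arbitrary. Notice that $t_1>1-S$ if $A$ is large.

On $|x|=1/4$ we have $\Phi\le1/5$. On $|x|=3$ and at $t=t_1$ we have $\Phi\le-bc_2$, with $c_2:=(5/2)^{-\gamma}-3^{-\gamma}<1$. If $\eta$ is small, \eqref{supply} shows that $\Phi<v$ on the parabolic boundary. Therefore $\Phi\le v$, and the last condition on $\beta$ gives $v>0$ in $B_2\times(-2,0)$. One more application of Theorem \ref{KS} a) to $(1/2-v)^+$ concludes the proof.
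\end{proof}

We now remove the assumption that a ball of liquid is already present. This is the main result of the section.

\begin{prop}[Melting]\label{melt}
There is a universal $c_*>0$ such that if $v\in\Sup$ and $v\ge-1$ in $Q_2$, and
$$|\{v<1/2\}\cap Q_2|\le\mu:=c_*\kappa^{1+n/2},$$
then $v\ge1/4$ in $Q_{1/2}$.
\end{prop}

\begin{proof}
It suffices to show that $v>0$ in $Q_1$, since then Theorem \ref{KS} a) applies to $(1/2-v)^+$. Fix $z_0=(x_0,t_0)\in Q_1$, let $E=\{v<1/2\}\cap Q_2$, and set
$$\eps=\kappa\,\min\Big\{\frac1{25},\ \rho_0^2,\ \frac3{4A}\Big\}.$$

\smallskip
{\it Step 1.} Choice of a starting point.

Consider the long cylinders and the maximal function
$$\mathcal C_\rho(z)=B_{4\rho}(x)\times(t-\rho^2/\eps,\,t+\rho^2/\eps),\qquad m(z)=\sup_{\rho>0}\frac{|E\cap\mathcal C_\rho(z)|}{|\mathcal C_\rho(z)|}.$$
After a dilation of the time variable these are the balls of the parabolic metric. Hence $|\{m>s\}|\le C(n)|E|/s$, with a constant independent of $\eps$. We take $s=\eta\eps/(2|B_4|)$. The set
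$$B_{\sqrt{\eps/2}}(x_0)\times(t_0-1,t_0-1/2)\subset Q_2$$
has measure $c(n)\eps^{n/2}$. If $c_*$ is small, it contains a point $z_1=(x_1,t_1)$ outside $E\cup\{m>s\}$. Thus
\begin{equation}\label{good}
v(z_1)\ge1/2,\qquad\qquad |E\cap\mathcal C_\rho(z_1)|\le\eta\rho^{n+2}\quad\hbox{for all }\rho>0.
\end{equation}

\smallskip
{\it Step 2.} $v>0$ on the paraboloid
$$P=\{(x,t)\ |\ |x-x_1|^2\le\eps(t-t_1),\ t\le t_0\},$$
which contains $z_0$.

Otherwise the compact set $P\cap\{v\le0\}$ has a point $z^*=(x^*,t^*)$ with smallest time coordinate, and $t^*>t_1$ by \eqref{good}. Let
$$\rho^2=\eps(t^*-t_1)\le\eps,\qquad S=\frac3{4\eps}\ge\frac A\kappa.$$
The cylinder $B_{4\rho}(x_1)\times(t^*-S\rho^2,t^*)$ is contained in $Q_2\cap\mathcal C_\rho(z_1)$. During its time interval the sections of $P$ have radius at least $\rho/2$, and $v>0$ on them by the choice of $t^*$. Together with \eqref{good}, this allows us to apply Lemma \ref{step}, and
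$$v\ge1/4\quad\hbox{in}\quad B_{3\rho/2}(x_1)\times(t^*-\rho^2,t^*).$$
Since $|x^*-x_1|\le\rho$, we may use Lemma \ref{pers}, dilated by $\rho$, in $\overline B_{\rho/4}(x^*)\times[t^*-\theta^2\rho^2,t^*]$. It gives $v(z^*)\ge1/10$, a contradiction.
\end{proof}

\section{The modulus of continuity}

We say that $u$ is \emph{admissible} if $u\in\Sub$ and $u$ is the pointwise infimum of a family $\mathcal V\subset\Sup$. By Lemma \ref{comp}, every solution of \eqref{P} is admissible, with $\mathcal V=\{u\}$. Theorem \ref{T1} is therefore a special case of the following result.

\begin{thm}\label{T4}
If \eqref{G} holds with $q\ge1$, then every bounded admissible function in $Q_1$ satisfies \eqref{mod}, with $\sigma=2p/(n+2)$ and $p$ as in Theorem \ref{KS}. In particular, it is continuous.
\end{thm}

The proof is an iteration of the next lemma.

\begin{lem}[Dichotomy]\label{dich}
Assume \eqref{Gk}, and let $u$ be admissible with $|u|\le1$ in $Q_3$. Then, for a universal $c_0>0$, either

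i) $|u|\le1-c_0\kappa^{1/\sigma}$ in $Q_\theta$, or

ii) $u\ge1/10$ in all of $Q_\theta$, or $u\le-1/10$ in all of $Q_\theta$.
\end{lem}

\begin{proof}
Let $Q^-$ be as in Theorem \ref{KS} and $\mu$ as in Proposition \ref{melt}. Notice that $\mu^{1/p}=c\kappa^{1/\sigma}$. We assume that ii) fails and prove i).

We claim that
\begin{equation}\label{both}
|\{u<1/2\}\cap Q^-|>\mu,\qquad\qquad|\{u>-1/2\}\cap Q^-|>\mu.
\end{equation}
Suppose that the first inequality fails. Every $v\in\mathcal V$ satisfies $v\ge u\ge-1$, so Proposition \ref{melt} applies to $v$ in $Q^-$. It gives $v\ge1/4$ on $\overline B_{1/4}$ at time $-3\theta^2$. By Lemma \ref{pers}, $v\ge1/10$ in $Q_\theta$. Taking the infimum over $v$, we are in case ii). If the second inequality fails, we apply the same argument to $-u$, which is in the class $\Sup$ of the law \eqref{flip}, and we reach ii) again. This proves \eqref{both}.

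By \eqref{pm}, the functions $1-u^+$ and $1-v^-$, $v\in\mathcal V$, are nonnegative Pucci supersolutions in $Q_3$. By \eqref{both}, each of them is at least $1/2$ on a subset of $Q^-$ of measure $\mu$. Theorem \ref{KS} b) bounds them below by $c\mu^{1/p}$ in $Q_\theta$, and i) follows.
\end{proof}

When ii) occurs the free boundary is no longer present, and we have the usual decay.

\begin{lem}\label{one}
Let $u$ be bounded and admissible in $Q_3$, with $u>0$ everywhere or $u<0$ everywhere. Then $\osc_{Q_\theta}u\le(1-c_1)\osc_{Q_3}u$, with $c_1>0$ universal.
\end{lem}

\begin{proof}
Let $m$ and $M$ be the infimum and supremum of $u$ in $Q_3$. Then $M-u$ is a nonnegative Pucci supersolution. Also, $u-m$ is an infimum of nonnegative Pucci supersolutions: the functions $v-m$ if $u>0$, and the functions $-v^--m$ if $u<0$, with $v\in\mathcal V$. One of $M-u$ and $u-m$ is at least $(M-m)/2$ on half of $Q^-$, and we apply Theorem \ref{KS} b).
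\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Fix $z_0\in\overline Q_{1/2}$. Let $r_k=\frac16(\theta/3)^k$, and define
$$\omega_0=1+\|u\|_{L^\infty(Q_1)},\qquad\omega_{k+1}=(1-c\kappa_k^{1/\sigma})\,\omega_k,\qquad
\kappa_k=\begin{cases}\omega_k/(L\omega_0)&\hbox{if } q=1,\\ 1/L&\hbox{if } q>1.\end{cases}$$
We take $c\le\min\{c_0,c_1,1/2\}$ universal. If $q>1$ we also require $(1-c)^q\ge(\theta/3)^{q-1}$. With these choices, for all $k$,
$$r_k\le\omega_k,\qquad\qquad\kappa_k\le\min\{1,\ L^{-1}\omega_k^qr_k^{1-q}\}.$$
By \eqref{G} and \eqref{scale}, the rescaling
$$u_k(x,t)=\omega_k^{-1}u(x_0+r_kx,\,t_0+r_k^2t)$$
is admissible in $Q_3$ for a law that satisfies \eqref{Gk} with $\kappa=\kappa_k$. Here we used that $a^q\ge a$ for $a\ge1$.

We have $|u_0|\le1$ in $Q_3$. If $|u_k|\le1$ in $Q_3$ and i) holds in Lemma \ref{dich}, then $|u_{k+1}|\le1$ in $Q_3$, and we continue. If ii) holds for the first time at $k=k_0$, then $u$ has a strict sign in $Q_{3r_{k_0+1}}(z_0)$, and its oscillation there is at most $\omega_{k_0}$. From then on we apply Lemma \ref{one} at each scale. Since $c\le c_1$, in all cases
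$$\osc_{Q_{3r_{k+1}}(z_0)}u\le2\omega_k\qquad\hbox{for all } k\ge0.$$

If $q>1$, the sequence $\omega_k/\omega_0$ decays geometrically at a universal rate. If $q=1$, the numbers $y_k=\omega_k/\omega_0$ satisfy $y_{k+1}=y_k(1-c'y_k^{1/\sigma})$ with $c'$ universal. Hence
$$y_{k+1}^{-1/\sigma}\ge y_k^{-1/\sigma}+c'/\sigma,\qquad\hbox{and so}\qquad y_k\le C(1+k)^{-\sigma}.$$
This proves \eqref{mod}. Since \eqref{G} is preserved by parabolic dilations with $r\le1$, the estimate can be applied near every point of $Q_1$, and $u$ is continuous.
\end{proof}

\begin{rem}
i) The operators enter only through the Pucci inequalities. Thus Theorem \ref{T4} also covers equations with measurable coefficients.

ii) The definition of the classes imposes no equation on $\{u=0\}$, so mushy regions are allowed.

iii) For $\F^\pm=\Delta$ the functions $u^\pm$ are subcaloric, and one may take $p=1$ in the proof of Lemma \ref{dich}. This gives $\sigma=2/(n+2)$, the exponent found in \cite{BKU} for the classical law when $n\ge3$, for every law satisfying \eqref{G} with $q=1$.
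\end{rem}

\section{Perron's method}

In this section we prove Theorem \ref{T2}. The scheme is Ishii's version of Perron's method \cite{CIL}. As in \cite{BDS}, continuity is obtained from an estimate, and no comparison principle between viscosity solutions is needed.

The family $\mathcal A$ contains the large constants and is closed under taking minima. By \eqref{pm} and the maximum principle, its elements are bounded below by $-\|\varphi\|_{L^\infty}$. Hence $u$ is bounded and upper semicontinuous.

Let $O$ be an open set with $\overline O\subset\Omega_T$, and let $\Phi\in C(\overline O)$ be a supersolution in $O$. If $v\in\mathcal A$ and $v\le\Phi$ on $\p O$, then the function equal to $\min\{v,\Phi\}$ in $O$ and to $v$ elsewhere belongs to $\mathcal A$. If $u<\Phi$ on $\p O$, such a $v$ can be found, by compactness, as the minimum of finitely many elements of $\mathcal A$. Therefore
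\begin{equation}\label{glue}
u<\Phi\quad\hbox{on }\p O\qquad\Longrightarrow\qquad u\le\Phi\quad\hbox{in } O.
\end{equation}

\medskip
\noindent{\it Proof of Theorem \ref{T2}.} We proceed in five steps.

\medskip
{\it Step 1.} $u=\varphi$ on $\p_p\Omega_T$, and $u$ is continuous at these points.

\smallskip
Fix $z_0=(x_0,t_0)\in\p_p\Omega_T$ with $t_0<T$. If $t_0=0$, let
$$h=|x-x_0|^2+Nt,\qquad N=2n\Lambda+1.$$
If $t_0>0$, let $B_R(y)$ be an exterior ball whose closure meets $\overline\Omega$ only at $x_0$, and let
$$h=R^{-\gamma}-|x-y|^{-\gamma}+c(t-t_0)^2,$$
with $c>0$ small. In both cases $h(z_0)=0$, $h>0$ in the rest of $\overline{\Omega_T}$, and $h_t>\M^+(D^2h)$ in $\overline{\Omega_T}$.

Let $k>\varphi(z_0)$ with $k\ne0$. Choose $h_0>0$ such that $\varphi<k$ on $\p_p\Omega_T\cap\{h\le h_0\}$, and fix $a>2\|\varphi\|_{L^\infty}/h_0$. Define
$$\Phi=k+ah\quad\hbox{if } k>0,\qquad\qquad\Phi=[h-s]_{a,b},\quad b=|k|/s,\quad\hbox{if } k<0,$$
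where $0<s\le h_0/2$. Then $\Phi(z_0)=k$ and $\Phi>\varphi$ on $\p_p\Omega_T$.

In the case $k<0$ we claim that $h_t>H_{a,b}[h]$ on $\{h=s\}$ if $s$ is small. If $t_0=0$, then on this set $H_{a,b}[h]\le H_{a,0}[h]\le C\sqrt s<N$. If $t_0>0$, then $|\nabla h|$ is bounded above and away from zero, and $H_{a,b}[h]\to-\infty$ uniformly as $b\to\infty$, by \eqref{G}. The claim follows. In both cases Lemma \ref{class} gives $\Phi\in\mathcal A$, and thus $\limsup_{z\to z_0}u(z)\le k$.

For the opposite inequality we carry out the construction for $-\varphi$ and the law \eqref{flip}, and change the sign of the result. We obtain a lower barrier in $\overline\Omega\times[0,t_2]$ that is less than $\varphi$ on the parabolic boundary, and whose value at $z_0$ is as close to $\varphi(z_0)$ as we wish. Here $t_2\in(t_0,T)$, and if $t_0=0$ we take $t_2\le s/(2N)$, so that $\nabla h\ne0$ on $\{h=s\}$. By Lemma \ref{comp} this barrier lies below every $v\in\mathcal A$, hence below $u$.

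\medskip
{\it Step 2.} $u\in\Sub$, and $u_t\le\F^\pm(D^2u,z)$ at the points where $\pm u>0$.

\smallskip
Assume that $\phi$ touches $u$ strictly from above at $z_0$, with $\pm u(z_0)>0$ and $\phi_t>\F^\pm(D^2\phi,z_0)$ at $z_0$. In a small ball $O$ around $z_0$, and for small $\eps>0$, the function $\phi-\eps$ has a strict sign, is a supersolution, and is greater than $u$ on $\p O$. This contradicts \eqref{glue} at $z_0$.

Now let $\Phi=[\psi]_{a,b}$ be an upper barrier in $D=\overline U\times[t_1,t_2]\subset\Omega_T$, with $u<\Phi$ on $\p_pD$. For small $\tau,\eps_0>0$ the following hold in $D'=\overline U\times[t_1,t_2+\tau]$: we have $u<\Phi$ on $\p_pD'$, $\psi_t>\M^+(D^2\psi)$ in $D'$, and $\psi_t>H_{a,b}[\psi]$ where $|\psi|\le\eps_0$. Set
$$\tilde\psi=\psi+K\big((t-t_2)^+\big)^3,$$
with $K$ large. Then $[\tilde\psi]_{a,b}>u$ on the whole of $\p D'$. Also $\tilde\psi_t\ge\psi_t$, and $\tilde\psi$ has the same space derivatives as $\psi$. At a zero of $\tilde\psi$, either $|\psi|\le\eps_0$ or $\tilde\psi_t\ge\psi_t+3K^{1/3}\eps_0^{2/3}$. In both cases $\tilde\psi_t>H_{a,b}[\tilde\psi]$ if $K$ is large. By Lemma \ref{class} and \eqref{glue}, $u\le[\tilde\psi]_{a,b}$ in $D'$. In particular $u\le\Phi$ in $D$.

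\medskip
{\it Step 3.} $u$ is continuous.

\smallskip
By Step 2 and Lemma \ref{comp}, $u$ is admissible with $\mathcal V=\mathcal A$. Theorem \ref{T4} gives the continuity in $\Omega_T$, and Step 1 gives it on $\p_p\Omega_T$.

\medskip
{\it Step 4.} $u\in\mathcal A$.

\smallskip
Since $u$ is continuous and $\mathcal A$ is closed under minima, there are $v_j\in\mathcal A$ converging to $u$ locally uniformly. The supersolution property in $\{u\ne0\}$ passes to the limit.

Assume that $[\psi]_{a,b}$ touches $u$ from below at $z_0\in F(u)$, with $\nabla\psi\ne0$ and $\psi_t<H_{a,b}[\psi]$ at $z_0$. We may assume \eqref{norm}. After subtracting $|z-z_0|^4$ from $\psi$, the function $u^+/a-u^-/b-\psi$ has a strict local minimum at $z_0$. Then $v_j^+/a-v_j^-/b-\psi$ has local minima at points $z_j\to z_0$, where both strict inequalities for $\psi$ still hold. If $v_j(z_j)\ne0$ we contradict the equation for $v_j$, and if $v_j(z_j)=0$ we contradict its free boundary condition.

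As a consequence of this step, \eqref{glue} holds under the weaker assumption $u\le\Phi$ on $\p O$.

\medskip
{\it Step 5.} $u$ is a subsolution.

\smallskip
In $\{u\ne0\}$ this was shown in Step 2. Let $z_0\in\{u\le0\}^\circ$ with $u(z_0)=0$. Assume that $\phi$ touches $u$ strictly from above at $z_0$, and $\phi_t>\F^-(D^2\phi,z_0)$ there. In a small ball $O\subset\{u\le0\}$ the function $\min\{\phi-\eps,0\}$ is a supersolution, because it has no positive phase. For small $\eps$ it is at least $u$ on $\p O$, and it is negative at $z_0$. This contradicts \eqref{glue}.

Finally, assume that $[\psi]_{a,b}$ touches $u$ from above at $z_0\in F(u)$, with $\nabla\psi\ne0$ and $\psi_t>H_{a,b}[\psi]$ at $z_0$. Here $b=0$ is allowed, and we may assume \eqref{norm}. Let
$$\tilde\psi=\psi+|z-z_0|^4-\rho^4\qquad\hbox{in}\quad O=\{|z-z_0|<\rho\}.$$
For small $\rho$, Lemma \ref{class} shows that $[\tilde\psi]_{a,b}$ is a supersolution in $O$, and it is at least $u$ on $\p O$. Hence $u\le[\tilde\psi]_{a,b}\le0$ near $z_0$. This is impossible since $z_0\in\p\{u>0\}$.
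\qed

\section{The sharpness of the growth condition}

In this section we prove Proposition \ref{T3}. It suffices to treat $n=3$, since we may add dummy variables. We write $r=|x|$, and $X\approx Y$ means that $X/Y$ lies between two positive constants depending only on $q$.

\begin{proof}[Proof of Proposition \ref{T3}]
For $s>e$ let
$$f(s)=s^{-1-k},\quad k=\frac1{1+q}\in\Big(\frac12,1\Big),\quad\hbox{if } q<1,\qquad f(s)=s^{-3/2}(\log s)^{-3}\quad\hbox{if } q=1.$$
All integrals below are over $(e,\infty)$. The number $I=\int\sqrt s\,f\,ds$ is finite. We set $A=2I$ if $q<1$, and $A=I$ if $q=1$. For $r>0$ and $t<0$ define
$$U(r,t)=A-\frac1r\int\big(1-e^{st-r\sqrt s}\big)f\,ds=A-h(r,t)-\frac{m(t)}r,$$
where
$$m(t)=\int(1-e^{st})f\,ds,\qquad h(r,t)=\int e^{st}\,\frac{1-e^{-r\sqrt s}}r\,f\,ds.$$
The function $U$ is caloric, because $1/r$ and $e^{st-r\sqrt s}/r$ are caloric in $\R^3\setminus\{0\}$. Moreover
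$$0\le h\le I,\qquad 0\le-h_r\le\frac12\int se^{st}f\,ds,$$
so $U$ is increasing in $r$ and bounded above by $A$.

Let $|t|$ be small, $\ell=|\log|t||$, and $r\le|t|^{1/2}$. Splitting the integrals at $s=1/|t|$ we find
$$m\approx|t|^{-1}f(1/|t|),\qquad\int se^{st}f\,ds\approx\int se^{st-r\sqrt s}f\,ds\approx\frac m{|t|},$$
and therefore
\begin{equation}\label{der}
U_r\approx\frac m{r^2},\qquad\qquad U_t\approx\frac m{r|t|}.
\end{equation}
If $q<1$, then $A-h\approx1$. If $q=1$, then
$$A-h=\int\Big(1-e^{st}\,\frac{1-e^{-r\sqrt s}}{r\sqrt s}\Big)\frac{ds}{s(\log s)^3}\approx\ell^{-2}.$$
Indeed, the term in parentheses lies in $[1-1/e,1]$ for $s\ge1/|t|$, and in $[0,2\sqrt{s|t|}]$ for $s\le1/|t|$.

It follows that $U(\cdot,t)$ has exactly one zero $\rho(t)\ll|t|^{1/2}$, and $\rho=m/(A-h)$. The function $u=U^+$, extended by zero at $x=0$, is bounded and has the smooth free boundary $|x|=\rho(t)$. By \eqref{der}, on the free boundary $|\nabla u^+|\approx m/\rho^2$ and $V=U_t/U_r\approx\rho/|t|$. Explicitly,
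$$\begin{array}{llll}
q<1:\quad&\rho\approx|t|^k,\quad&|\nabla u^+|\approx|t|^{-k},\quad&V\approx|t|^{k-1}=|t|^{-kq};\\[4pt]
q=1:&\rho\approx|t|^{1/2}\ell^{-1},\quad&|\nabla u^+|\approx|t|^{-1/2}\ell^{-1},\quad&V\approx|t|^{-1/2}\ell^{-1}.
\end{array}$$
In both cases $V=g(t)|\nabla u^+|^q$ with $g$ continuous and $g\approx1$. Thus $u$ is a classical solution of \eqref{P} for small $|t|$. It is also a viscosity solution, by the first order computation in Lemma \ref{class}.

Finally, $u(0,t)=0$, while on $|x|=|t|^{1/2}$ we have $u\approx1$ if $q<1$ and $u\approx\ell^{-2}$ if $q=1$. This gives the lower bounds on the oscillation.
\end{proof}

\end{document}
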